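\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Piltz Divisor Problem for Four Factors]{Mean Square and Limiting Distribution in the\\ Piltz Divisor Problem for Four Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the mean square of the remainder $\Delta_4(x)$
in the Piltz divisor problem, and we show that $x^{-3/8}\Delta_4(x)$ has a limiting
distribution with an entire density. Both statements were previously conditional.
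They rest on an essentially sharp bound for the eighth moment of the Riemann zeta
function on a line to the left of Heath-Brown's line $\Re s=5/8$, which we obtain by
combining estimates of Guth and Maynard with estimates of de Faveri and Pandey.
We then extend the results to ideal counting in abelian quartic fields, and we compute
the variance of $d_4(n)$ in a range of short intervals.
\end{abstract}

\maketitle

\section{Introduction}

Many remainders in number theory are expected to behave, after normalization,
like almost periodic functions, and so to have an asymptotic variance and a limiting
distribution. A basic example comes from the number $d_k(n)$ of ways of writing $n$
as an ordered product of $k$ positive integers. Set
\[
\Delta_k(x)=\sum_{n\leq x}d_k(n)-\Res_{s=1}\frac{\zeta(s)^kx^s}{s}.
\]
The functional equation of $\zeta(s)$ leads to the formal expansion
\begin{equation}\label{eq:formal}
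\Delta_k(x)\approx\frac{x^{\frac{k-1}{2k}}}{\pi\sqrt k}\sum_{n\geq1}
\frac{d_k(n)}{n^{\frac{k+1}{2k}}}\cos\Big(2\pi k(nx)^{1/k}+\frac{(k-3)\pi}{4}\Big),
\end{equation}
and hence to the prediction
\begin{equation}\label{eq:tong}
\int_1^X\Delta_k(x)^2\,dx\sim\frac{X^{2-1/k}}{(4k-2)\pi^2}
\sum_{n\geq1}\frac{d_k(n)^2}{n^{1+1/k}}.
\end{equation}
This was proved by Cram\'er \cite{cramer} for $k=2$, and in 1956 by Tong \cite{tong}
for $k=3$. In the same two cases Heath-Brown \cite{hb92} showed that the normalized
remainder has a limiting distribution. We refer to \cite[Ch.~13]{ivic} and \cite{zhai}
for accounts of the subject.

For $k\geq4$ formula \eqref{eq:tong} has been known only conditionally, for instance
under the Lindel\"of hypothesis. Let $\sigma_k$ be the infimum of the $\sigma\geq1/2$
such that
\[
\int_1^T|\zeta(\sigma+it)|^{2k}dt\ll T^{1+\eps}\qquad\text{for every }\eps>0.
\]
Tong showed that \eqref{eq:tong} holds if $\sigma_k<(k+1)/2k$, which for $k=4$ asks
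for $\sigma_4<5/8$. In 1981 Heath-Brown \cite{hb81} proved $\sigma_4\leq5/8$. This gives
the upper bound $O(X^{7/4+\eps})$ for the mean square of $\Delta_4$, but it just misses
the asymptotic formula. Our first result settles the case $k=4$.

\begin{theorem}\label{thm:meansquare}
For $X\geq2$ and every $\eps>0$ we have
\[
\int_1^X\Delta_4(x)^2\,dx=\frac{X^{7/4}}{14\pi^2}\sum_{n\geq1}\frac{d_4(n)^2}{n^{5/4}}
+O\big(X^{\frac74-\frac1{7004}+\eps}\big).
\]
\end{theorem}

The reason behind Theorem \ref{thm:meansquare} is the following estimate, which to our
knowledge is the first improvement on Heath-Brown's bound for $\sigma_4$.

\begin{theorem}\label{thm:eighth}
Let $\theta=\frac58-\frac1{7000}$. For $T\geq2$ and every $\eps>0$ we have
\[
\int_1^T|\zeta(\theta+it)|^8dt\ll T^{1+\eps}.
\]
In particular $\sigma_4\leq\theta<5/8$.
\end{theorem}

\begin{remark}
The proof concerns the set of $t\leq T$ where a zeta sum of length $M\leq T^{1/2}$ has
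size $M^\sigma$. The classical estimates give exactly $5/8$ along a whole curve of
parameters, made of the segment $\sigma=3/4$, $T^{2/5}\leq M\leq T^{1/2}$, and of an arc
on which $M^{4\sigma-1}=T$. We use two recent advances, and the depth of the proof lies
in them. The large value estimates of Guth and Maynard \cite{gm} gain on the segment,
but not at its endpoint $M=T^{1/2}$. The moment bounds in the preprint of de Faveri and
Pandey \cite{dfp} gain on the arc, but on the segment only for $M>T^{7/15}$. Our
observation is that together they cover the curve. We have not tried to optimize
the exponents.
\end{remark}

\begin{remark}
Theorem \ref{thm:meansquare} can be deduced from Theorem \ref{thm:eighth} and Tong's
criterion, which Cao, Tanigawa, and Zhai \cite{ctz} extended to a large class of
Dirichlet series. We give a direct proof, because the other theorems require knowing
that \eqref{eq:formal} holds in mean square. The cases $k\geq5$ of \eqref{eq:tong}
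remain open.
\end{remark}

We turn to the distribution of the values of $\Delta_4$.

\begin{theorem}\label{thm:distribution}
There is a probability measure $\mu$ on $\RR$ such that
\[
\lim_{X\to\infty}\frac1X\int_1^Xg\big(x^{-3/8}\Delta_4(x)\big)\,dx=\int_\RR g\,d\mu
\]
for every continuous function $g$ with $g(u)\ll1+u^2$. The measure $\mu$ has a density,
which extends to an entire function. For $V\geq1$ and every $\eps>0$ its tails satisfy
\[
\mu(\{u:|u|\geq V\})\ll\exp(-V^{8/3-\eps}).
\]
\end{theorem}

\begin{remark}
We describe $\mu$ explicitly in \eqref{eq:model}. A nonzero entire function has isolated
zeros, so every interval has positive measure. Thus, for each $V>0$, both inequalities
$\Delta_4(x)>Vx^{3/8}$ and $\Delta_4(x)<-Vx^{3/8}$ hold on sets of positive density.
\end{remark}

\subsection{Applications to quartic fields and to short intervals}\label{sec:applications}

Let $K$ be an abelian number field of degree four or, more generally, a product of abelian
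number fields whose degrees add up to four. Let $\zeta_K(s)$ be the product of the Dedekind
zeta functions of the factors, and let $D$ be the product of the absolute values of their
discriminants. Then
\begin{equation}\label{eq:factor}
\zeta_K(s)=\sum_{n\geq1}\frac{a(n)}{n^s}=\zeta(s)L(s,\chi_1)L(s,\chi_2)L(s,\chi_3),
\end{equation}
where the $\chi_j$ are primitive Dirichlet characters, possibly trivial, whose conductors
divide $D$. In particular $0\leq a(n)\leq d_4(n)$. The remainder in the ideal counting
problem is
\[
\Delta_K(x)=\sum_{n\leq x}a(n)-\Res_{s=1}\frac{\zeta_K(s)x^s}{s},
\]
and the choice $K=\QQ^4$ gives back $\Delta_4$.

\begin{theorem}\label{thm:fields}
For $K$ as above, $X\geq2$, and every $\eps>0$, we have
\[
\int_1^X\Delta_K(x)^2\,dx=\frac{D^{1/4}X^{7/4}}{14\pi^2}\sum_{n\geq1}\frac{a(n)^2}{n^{5/4}}
+O\big(X^{\frac74-\frac1{70028}+\eps}\big).
\]
Moreover, Theorem \ref{thm:distribution} holds with $\Delta_K$ in place of $\Delta_4$.
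\end{theorem}

\begin{remark}
No new moment bound for Dirichlet $L$-functions is needed. The three factors $L(s,\chi_j)$
only have to reach the threshold $5/8$, and the saving in the single factor $\zeta(s)$
carries the product past it. We do not treat non-abelian quartic fields.
\end{remark}

Our last result concerns sums of $d_4(n)$ over intervals that are shorter, by a small
power of $x$, than the natural wavelength $x^{3/4}$ in \eqref{eq:formal}.

\begin{theorem}\label{thm:short}
For $2\leq L\leq X^{1/7005}$ we have
\[
\frac1X\int_X^{2X}\Big(\Delta_4\Big(x+\frac{x^{3/4}}L\Big)-\Delta_4(x)\Big)^2dx
=C\,\frac{X^{3/4}(\log L)^{15}}{L}\Big(1+O\Big(\frac1{\log L}\Big)\Big),
\]
where
\[
C=\frac{4(2^{7/4}-1)}7\cdot\frac{4^{15}\mathfrak a}{15!},\qquad
\mathfrak a=\prod_p\Big(1-\frac1p\Big)^{16}\sum_{j\geq0}\frac{d_4(p^j)^2}{p^j}.
\]
\end{theorem}

\begin{remark}
Lester \cite{lester} proved this formula for $L\leq X^{1/12-\eps}$ under the Lindel\"of
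hypothesis, and its analogue for $d_3$ unconditionally. It agrees with the prediction of
Keating, Rodgers, Roditty-Gershon, and Rudnick \cite{krrr}.
\end{remark}

Throughout, $\eps>0$ is arbitrarily small and may change from line to line. Implied
constants may depend on $\eps$, on $K$, and on fixed characters and weight functions.

\section{The eighth moment}\label{sec:eighth}

In this section we prove Theorem \ref{thm:eighth} and a version of it for $\zeta_K$.
We begin by stating the estimates that we import.

Let $|\alpha_n|\leq1$ and $1\leq N\leq T$. Suppose that
$|\sum_{N<n\leq2N}\alpha_nn^{it}|\geq N^\sigma$ at $R$ points $t\in[0,T]$ with mutual
distances at least $1$. Then
\begin{align}
R&\ll T^\eps\big(N^{2-2\sigma}+TN^{4-6\sigma}\big),\label{eq:huxley}\\
R&\ll T^\eps\big(N^{2-2\sigma}+N^{18/5-4\sigma}+TN^{12/5-4\sigma}\big).\label{eq:gm1}
\end{align}
The first is the Hal\'asz--Montgomery--Huxley estimate (see \cite{huxley} or
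\cite[(1.1)]{gm}), and the second is \cite[Th.~1.1]{gm}. If in addition $N\geq T^{5/6}$
and $7/10\leq\sigma\leq4/5$, then by \cite[Prop.~12.1]{gm}
\begin{equation}\label{eq:gm2}
R\ll T^\eps\big(N^{2-2\sigma}+T^{1/2}N^{3-4\sigma}+T^{6\sigma-21/5}N^{46/5-12\sigma}\big).
\end{equation}

On the critical line, de Faveri and Pandey \cite[Th.~1.1 and 1.2]{dfp} prove
\begin{equation}\label{eq:dfp}
\int_0^T|\zeta(\tfrac12+it)|^6dt\ll T^{37/30+\eps},\qquad
\int_0^T|\zeta(\tfrac12+it)|^{12}dt\ll T^{2-\kappa+\eps},
\end{equation}
with $\kappa=520/445121$ (the value is recorded after their Theorem 1.2). Note that
$\kappa>8/7000$. For a fixed character $\chi$, Meurman's extension \cite{meurman} of
Heath-Brown's twelfth moment bound \cite{hb78} gives
\begin{equation}\label{eq:meurman}
\int_{-T}^T|L(\tfrac12+it,\chi)|^{12}dt\ll T^{2+\eps}.
\end{equation}

Fix a primitive character $\chi$ and a smooth function $w$ supported in $[1,2]$. For $T$
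large and $1/2\leq M\leq T^{1/2}$, set
\[
A(t)=\sum_n\chi(n)w(n/M)n^{-it},\qquad
\|A\|_p=\Big(\frac1T\int_{T^{1/2}}^T|A(t)|^pdt\Big)^{1/p}.
\]
The trivial bound, and the mean value theorem for the polynomial $A^2$, give
\begin{equation}\label{eq:trivial}
\|A\|_\infty\ll M,\qquad\|A\|_4\ll T^\eps M^{1/2}.
\end{equation}
By Mellin inversion, with $\tilde w(s)=\int_0^\infty w(u)u^{s-1}du$, we have
\[
A(t)=\frac1{2\pi}\int_\RR L(\tfrac12+it+iv,\chi)\,\tilde w(\tfrac12+iv)M^{1/2+iv}dv
+\mathbf 1_{\chi=1}\,\tilde w(1-it)M^{1-it}.
\]
As $\tilde w$ decays rapidly, the last term and the range $|v|>T$ are negligible for
$T^{1/2}\leq t\leq T$. Hence, by Minkowski's inequality, for fixed $p\geq1$
\begin{equation}\label{eq:transfer}
\int_{T^{1/2}}^T|A(t)|^pdt\ll M^{p/2}\Big(1+\int_{-2T}^{2T}|L(\tfrac12+it,\chi)|^pdt\Big).
\end{equation}

\begin{prop}\label{prop:zetasum}
Let $\delta=1/7000$ if $\chi$ is trivial, and $\delta=0$ otherwise. Then
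\[
\|A\|_8\ll T^\eps M^{5/8-\delta}.
\]
\end{prop}

For $\delta=0$ the argument below is essentially that of \cite{hb81}.

\begin{proof}
We may assume $M\geq2$. By \eqref{eq:trivial}, the points where
$|A(t)|\leq M^{3/4-2\delta}$ contribute to $\|A\|_8^8$ at most
$M^{3-8\delta}\|A\|_4^4\ll T^\eps M^{5-8\delta}$, which is acceptable. The remaining points
are covered by $O(\log T)$ sets
\[
E=\{t\in[T^{1/2},T]:M^\sigma<|A(t)|\leq2M^\sigma\},\qquad\sigma\geq\tfrac34-2\delta.
\]
Put $N=M^2\leq T$. It suffices to show that each of these sets has measure
\begin{equation}\label{eq:target}
|E|\ll T^\eps B,\qquad\text{where }B=TM^{5-8\delta-8\sigma}=TN^{5/2-4\delta-4\sigma}.
\end{equation}

The square $A^2$ is the sum of two Dirichlet polynomials, supported on $(N,2N]$ and
$(2N,4N]$, with coefficients $O(T^\eps)$. At each point of $E$ one of them has modulus at
least $N^\sigma/2$. The measure of a set is at most twice the size of a maximal
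$1$-separated subset. After normalizing the coefficients, and replacing $T$ by $2T$, we may
therefore bound $|E|$ by the right-hand sides of \eqref{eq:huxley}--\eqref{eq:gm2} in their
ranges of validity. The first term in each of them is
\[
N^{2-2\sigma}=QB,\qquad\text{where }Q=N^{2\sigma-1/2+4\delta}/T.
\]

\emph{Case 1: $\sigma\geq3/4+2\delta$.}
Here $TN^{4-6\sigma}/B=N^{3/2+4\delta-2\sigma}\leq1$. If $Q\leq1$, then \eqref{eq:huxley}
gives \eqref{eq:target}. Suppose that $Q>1$. The twelfth moment of $L(\frac12+it,\chi)$ is
$O(T^{2-8\delta+\eps})$, by \eqref{eq:dfp} or \eqref{eq:meurman}. Thus \eqref{eq:transfer}
with $p=12$ gives
\[
|E|\ll T^{2-8\delta+\eps}N^{3-6\sigma}=T^\eps B\,\frac{(N/T)^{8\delta}}{Q}\leq T^\eps B.
\]
This completes the proof when $\delta=0$. In the remaining cases $\chi$ is trivial,
$\delta=1/7000$, and $|\sigma-3/4|\leq2\delta$.

\emph{Case 2: $N\leq T^{0.9}$.}
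We have $Q\leq N^{1+8\delta}/T\leq1$. The other two terms of \eqref{eq:gm1}, divided by $B$,
equal
\[
N^{11/10+4\delta}/T\qquad\text{and}\qquad N^{-1/10+4\delta}.
\]
Both are at most $1$, since $0.9\,(1.1+4\delta)<0.991$.

\emph{Case 3: $T^{0.9}<N\leq T^{0.94}$.}
We use \eqref{eq:gm2}. Again $Q\leq N^{1+8\delta}/T\leq1$. The second term, divided by $B$,
equals $(N^{1+8\delta}/T)^{1/2}\leq1$. The third term, divided by $B$, equals
\[
T^{6\sigma-26/5}N^{67/10+4\delta-8\sigma}\leq T^{-7/10+12\delta}N^{7/10+20\delta}\leq1,
\]
because $0.94\,(0.7+20\delta)<0.661$ and $0.7-12\delta>0.698$.

\emph{Case 4: $N>T^{0.94}$.}
By \eqref{eq:transfer} with $p=6$ and by \eqref{eq:dfp},
\[
|E|\ll T^{37/30+\eps}N^{3/2-3\sigma}=T^\eps B\cdot T^{7/30}N^{\sigma-1+4\delta}
\leq T^\eps B\cdot T^{7/30}N^{-1/4+6\delta}.
\]
Since $0.94\,(1/4-6\delta)>0.234>7/30$, we obtain \eqref{eq:target}.
\end{proof}

\begin{lemma}\label{lem:afe}
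Fix $\chi$, $p\geq1$, and $1/2\leq\theta<1$. Suppose that $\|A\|_p\ll T^\eps M^\theta$ for
every $w$, uniformly for $M\leq T^{1/2}$. Then
$\int_1^T|L(\theta+it,\chi)|^pdt\ll T^{1+\eps}$.
\end{lemma}

\begin{proof}
Let $T\leq t\leq2T$, and apply the approximate functional equation \cite[Th.~5.3]{ik} with
the test function $e^{u^2}$. Terms with $n>T^{1/2+\eps}$ are negligible. We split the other
terms by a smooth partition of unity, and write the cutoff functions as Mellin integrals
on the line $\Re u=\eps$. A block of length $M$ then has the coefficient $M^{-\theta}$ in
the first sum. After complex conjugation, it has the coefficient
$T^{1/2-\theta}M^{\theta-1}\ll T^\eps M^{-\theta}$ in the dual sum. Therefore
\[
L(\theta+it,\chi)\ll1+T^\eps\sum_{M,w}M^{-\theta}\int_{|v|\leq\log T}|A(t+v)|\,dv,
\]
where $M\leq T^{1/2+\eps}$ takes $O(\log T)$ values and $w$ is one of two fixed weights.
We apply Minkowski's inequality and the hypothesis, with $T^{1+2\eps}$ in place of $T$,
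and sum over dyadic ranges of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eighth}]
Combine Proposition \ref{prop:zetasum} with Lemma \ref{lem:afe} for $p=8$.
\end{proof}

\begin{prop}\label{prop:K}
Let $K$ be as in \S\ref{sec:applications}. Put $\delta=1/7000$ if $K=\QQ^4$, and
$\delta=1/70024$ otherwise. Then
\begin{equation}\label{eq:hyp}
\int_1^T|\zeta_K(\tfrac58-\delta+it)|^2dt\ll T^{1+\eps}.
\end{equation}
\end{prop}

\begin{proof}
For $K=\QQ^4$ this is Theorem \ref{thm:eighth}. Otherwise let $\delta_0=1/7000$, so that
$\delta=\delta_0/(10+24\delta_0)$. Define $p\in(4,8)$ and $q>8$ by
\[
\frac1p=\frac18+\delta,\qquad\frac1q=\frac18-3\delta.
\]
For any $\chi$, H\"older's inequality between $\|A\|_4\ll T^\eps M^{1/2}$ and
$\|A\|_8\ll T^\eps M^{5/8}$ gives
\[
\|A\|_p\ll T^\eps M^{3/4-1/p}=T^\eps M^{5/8-\delta}.
\]
For the trivial character we interpolate between $\|A\|_8\ll T^\eps M^{5/8-\delta_0}$ and
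$\|A\|_\infty\ll M$, which gives
\[
\|A\|_q\ll T^\eps M^{1-(3+8\delta_0)/q}=T^\eps M^{5/8-\delta}.
\]
By Lemma \ref{lem:afe}, on the line $\Re s=5/8-\delta$ the $q$-th moment of $\zeta$ and the
$p$-th moments of the $L(s,\chi_j)$ are $O(T^{1+\eps})$. Since $1/q+3/p=1/2$, the claim
follows from \eqref{eq:factor} and H\"older's inequality.
\end{proof}

\section{Asymptotic second moment}\label{sec:meansquare}

In this section we prove Theorem \ref{thm:meansquare} and the first part of Theorem
\ref{thm:fields}. We replace the remainder by a smoothed version, control the difference by
Plancherel's theorem, and expand the smoothed remainder by the functional equation. This is
the strategy of Lester \cite{lester}; see also \cite[\S12.5]{titchmarsh}.

Write $\Delta=\Delta_K$, and let $\delta$ be as in Proposition \ref{prop:K}. For $X$ large
we set
\[
\eta=\frac{\delta}{1+4\delta},\qquad N=X^{1/(2+8\delta)},\qquad U=(XN)^{1/4}.
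\]
Thus $\eta=1/7004$ for $K=\QQ^4$ and $\eta=1/70028$ otherwise. The parameters satisfy
\begin{equation}\label{eq:param}
N^{-2\delta}=X^{-1/4}N^{1/2}=X^{-\eta},\qquad N^{-1/4}\leq X^{-\eta},\qquad U\leq X^{3/8}.
\end{equation}
Let $r_1$ and $r_2$ be the total numbers of real and complex places of the factors of $K$,
so that $r_1+2r_2=4$. The functional equation reads $\zeta_K(s)=\gamma(s)\zeta_K(1-s)$, where
\[
\gamma(s)=D^{1/2-s}\Big(2(2\pi)^{s-1}\Gamma(1-s)\sin\frac{\pi s}2\Big)^4
\Big(\cot\frac{\pi s}2\Big)^{r_2}.
\]
The function $\gamma(s)/s$ is holomorphic for $\Re s<1$. By Stirling's formula, for bounded
$\Re s$ and $t=\Im s\geq1$,
\begin{equation}\label{eq:stirling}
\gamma(s)=\big(D(t/2\pi)^4\big)^{1/2-s}e^{i(4t+\pi r_1/4)}\big(1+O(1/t)\big),
\end{equation}
and the $j$-th derivative in $t$ of the last factor is $O(t^{-j-1})$ for $j\geq1$.

\subsection{Smoothing}
Let $c=3/8+\delta$, and define
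\begin{equation}\label{eq:smooth}
\Delta_U(x)=\frac1{2\pi i}\int_{(c)}\zeta_K(s)\,e^{s^2/U^2}\,\frac{x^s}s\,ds
=\frac1{\sqrt\pi}\int_\RR\Delta(xe^{2v/U})e^{-v^2}dv.
\end{equation}
To see that the two expressions agree, move the line of integration to $\Re s=2$ and use
$e^{s^2/U^2}=\pi^{-1/2}\int_\RR e^{2vs/U-v^2}dv$.

\begin{lemma}\label{lem:smoothing}
We have
\begin{align}
\int_X^{3X}(\Delta(x)-\Delta_U(x))^2dx&\ll X^{7/4-\eta+\eps},\label{eq:L2}\\
\int_X^{2X}\big(\Delta(x)^2-\Delta_U(x)^2\big)dx&\ll X^{7/4-\eta+\eps}.\label{eq:cross}
\end{align}
\end{lemma}

\begin{proof}
Put $G(t)=\zeta_K(c+it)/(c+it)$. By \eqref{eq:stirling}, for $|t|\geq1$ we have
$|G(t)|^2\ll|t|^{-1-8\delta}|\zeta_K(\frac58-\delta+it)|^2$. Hence \eqref{eq:hyp} gives
\begin{equation}\label{eq:G}
\int_{T\leq|t|\leq2T}|G(t)|^2dt\ll T^{-8\delta+\eps}\qquad(T\geq1),
\end{equation}
and in particular $G\in L^2(\RR)$. Let $f(u)=e^{-cu}\Delta(e^u)$ and
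$f_U(u)=e^{-cu}\Delta_U(e^u)$. The Fourier transform of $f_U$ is $G(t)e^{(c+it)^2/U^2}$,
which tends to $G$ in $L^2$ as $U\to\infty$. By the second expression in \eqref{eq:smooth},
$f_U\to f$ almost everywhere. So $f\in L^2(\RR)$, and its Fourier transform is $G$.

Write $\|h\|_{H^a}^2=\int_\RR|\hat h(t)|^2(1+t^2)^adt$. We have
$1-e^{(c+it)^2/U^2}\ll\min(1,(1+|t|)/U)^2$. Summing \eqref{eq:G} over dyadic $T$, we find
for $0\leq a<4\delta$
\begin{equation}\label{eq:sobolev}
\|f+f_U\|_{H^a}\ll_a1,\qquad\|f-f_U\|_{H^{-a}}\ll U^{-4\delta-a+\eps}.
\end{equation}
Taking $a=0$, we see that the integral in \eqref{eq:L2} is
\[
\ll X^{1+2c}U^{-8\delta+\eps}\ll X^{7/4+\eps}N^{-2\delta},
\]
as required. The integral in \eqref{eq:cross} equals
\[
X^{1+2c}\int_\RR(f-f_U)(u)\,(f+f_U)(u)\,\psi(u-\log X)\,du,\qquad
\psi(u)=e^{(1+2c)u}\mathbf 1_{[0,\log2]}(u).
\]
For $0\leq a<1/2$, multiplication by the indicator function of an interval is bounded on
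$H^a(\RR)$, see \cite{strichartz}. The same is then true of $\psi$ and, uniformly, of its
translates. By duality and \eqref{eq:sobolev} with $a=4\delta-\eps$, the last expression is
again $O(X^{1+2c}U^{-8\delta+\eps})$.
\end{proof}

\subsection{Expansion of the smoothed remainder}
Define
\[
b_n=\frac{D^{1/8}a(n)}{2\pi n^{5/8}},\qquad
\lambda_n=8\pi\Big(\frac nD\Big)^{1/4},\qquad
\varphi=\frac{(r_1-3)\pi}4,
\]
and
\[
S(x)=\sum_{n\geq1}b_nw_n(x)\cos(\lambda_nx^{1/4}+\varphi),\qquad
w_n(x)=\exp\Big(-\frac{\lambda_n^2x^{1/2}}{16U^2}\Big).
\]
For $X\leq x\leq3X$ the argument of the exponential has size $(n/N)^{1/2}$. Hence, for
every $j\geq0$,
\begin{equation}\label{eq:weights}
w_n(x)+X|w_n'(x)|\ll_j(1+n/N)^{-j},\qquad1-w_n(x)\ll(n/N)^{1/2}.
\end{equation}
Since $b_n\ll n^{-5/8+\eps}$, it follows that
\begin{equation}\label{eq:removew}
\sum_{n\geq1}b_n^2\big(1-w_n(x)^2\big)\ll N^{-1/4+\eps}\ll X^{-\eta+\eps}.
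\end{equation}

\begin{lemma}\label{lem:voronoi}
For $X\leq x\leq3X$ we have $\Delta_U(x)=x^{3/8}S(x)+O(X^{3/16+\eps})$.
\end{lemma}

\begin{proof}
We move the line in \eqref{eq:smooth} to $\Re s=-1$ and apply the functional equation.
This gives
\[
\Delta_U(x)=\zeta_K(0)+\sum_{n\geq1}\frac{a(n)}nJ(nx),\qquad
J(y)=\frac1{2\pi i}\int\gamma(s)\,e^{s^2/U^2}\,\frac{y^s}s\,ds,
\]
where $J$ may be computed on any vertical line with $\Re s<1$. The line $\Re s=-j$ gives
$J(y)\ll_jU^2(U^4/y)^j$. So the terms with $n>NX^\eps$ are negligible, as they are in $S(x)$.

For the other terms we take the line $\Re s=0$, and put $t_0=2\pi(y/D)^{1/4}$. The range
$|t|\leq2$ contributes $O(1)$, and negative $t$ give the complex conjugate of positive $t$.
For $t\geq1$, \eqref{eq:stirling} shows that
\[
\frac{\gamma(it)y^{it}}{it}=\frac{y^{1/2}t}{t_0^2}\,e^{i(\phi(t)+\pi r_1/4-\pi/2)}
\big(1+O(1/t)\big),\qquad\phi(t)=4t-4t\log\frac t{t_0}.
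\]
Note that $y^{1/2}/t_0^2$ is a constant, and that the $j$-th derivative of $e^{-t^2/U^2}$ is
$O_j(t^{-j})$ uniformly in $U$. Using a smooth partition of unity, we isolate the range
$t_0/4\leq t\leq4t_0$ and cut the rest into dyadic ranges $t\asymp T$ on which
$|\log(t/t_0)|\gg1$. On such a range $|\phi'|\gg1$, and repeated integration by parts bounds
the contribution by $O(1/T)$.

In the isolated range there is one stationary point, with $\phi(t_0)=4t_0$ and
$\phi''(t_0)=-4/t_0$. We substitute $t=t_0v$ and apply the method of stationary phase
\cite[Th.~7.7.5]{hormander} with large parameter $t_0$. Altogether we obtain
\[
J(y)=\frac{y^{1/2}}{\sqrt{2\pi t_0}}\,e^{-t_0^2/U^2}\cos(4t_0+\varphi)+O(t_0^{1/2}).
\]
For $y=nx$ we have $4t_0=\lambda_nx^{1/4}$ and $\sqrt{2\pi t_0}=2\pi(nx/D)^{1/8}$, so the
main terms add up to $x^{3/8}S(x)$. The errors contribute
\[
\ll\sum_{n\leq NX^\eps}\frac{d_4(n)}n(nX)^{1/8}\ll X^\eps U^{1/2}\ll X^{3/16+\eps}.\qedhere
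\]
\end{proof}

Combining Lemma \ref{lem:voronoi} with \eqref{eq:L2}, we obtain the mean square form of
\eqref{eq:formal}:
\begin{equation}\label{eq:approx}
\frac1X\int_X^{3X}\big(x^{-3/8}\Delta(x)-S(x)\big)^2dx\ll X^{-\eta+\eps}.
\end{equation}

\subsection{Diagonal and off-diagonal terms}

\begin{lemma}\label{lem:meanvalue}
Let $c_n$, $n\geq1$, be complex $C^1$ functions on $[X,2X]$ such that
\[
|c_n(x)|+X|c_n'(x)|\ll X^\eps n^{-5/8}(1+n/N)^{-2}.
\]
Then
\[
\frac1X\int_X^{2X}\Big(\Re\sum_{n\geq1}c_n(x)e^{i\lambda_nx^{1/4}}\Big)^2dx
=\frac1{2X}\int_X^{2X}\sum_{n\geq1}|c_n(x)|^2dx+O(X^{-\eta+\eps}).
\]
\end{lemma}

\begin{proof}
Expand the square using $(\Re z)^2=\frac12|z|^2+\frac12\Re(z^2)$. The diagonal of $|z|^2$
gives the main term. Every other term, with indices $m\leq n$ say, oscillates like
$e^{i\lambda x^{1/4}}$ with
\[
|\lambda|=\lambda_n\pm\lambda_m\gg(1+n-m)n^{-3/4}.
\]
One integration by parts saves a factor $|\lambda|X^{1/4}$. These terms therefore contribute
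\begin{align*}
&\ll X^{-1/4+\eps}\sum_{n\geq1}\frac{n^{1/8}}{(1+n/N)^2}\sum_{m\leq n}\frac{m^{-5/8}}{1+n-m}\\
&\ll X^{-1/4+\eps}\sum_{n\geq1}\frac{n^{-1/2}\log2n}{(1+n/N)^2}\ll X^{-1/4+\eps}N^{1/2},
\end{align*}
and we conclude by \eqref{eq:param}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meansquare} and of the first part of Theorem \ref{thm:fields}]
By \eqref{eq:weights}, Lemma \ref{lem:meanvalue} applies to
$c_n(x)=e^{i\varphi}b_nw_n(x)(x/X)^{3/8}$. Together with \eqref{eq:removew}, it gives
\[
\int_X^{2X}x^{3/4}S(x)^2dx=\frac12\sum_{n\geq1}b_n^2\int_X^{2X}x^{3/4}dx+O(X^{7/4-\eta+\eps}).
\]
By Lemma \ref{lem:voronoi} and the Cauchy--Schwarz inequality, the left-hand side differs
from $\int_X^{2X}\Delta_U^2\,dx$ by $O(X^{25/16+\eps})$. By \eqref{eq:cross} we may then
replace $\Delta_U$ by $\Delta$. Summing over dyadic intervals we get
\[
\int_1^X\Delta(x)^2dx=\frac27X^{7/4}\sum_{n\geq1}b_n^2+O(X^{7/4-\eta+\eps}),
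\]
which is the stated formula.
\end{proof}

\section{Limiting distribution}\label{sec:distribution}

In this section we prove Theorem \ref{thm:distribution} and the second part of Theorem
\ref{thm:fields}. Once \eqref{eq:approx} is available, we can follow the method of
Heath-Brown \cite{hb92} and Bleher \cite{bleher}. For an integer $R\geq1$ put
\[
F(x)=x^{-3/8}\Delta(x),\qquad F_R(x)=\sum_{n\leq R}b_n\cos(\lambda_nx^{1/4}+\varphi).
\]
The next lemma says that $F(y^4)$ is almost periodic in the sense of Besicovitch.

\begin{lemma}\label{lem:B2}
For every $R\geq1$ we have
\[
\limsup_{X\to\infty}\frac1X\int_1^X(F(x)-F_R(x))^2dx\leq\frac12\sum_{n>R}b_n^2.
\]
\end{lemma}

\begin{proof}
It is enough to prove the bound for the averages over $[X,2X]$. By \eqref{eq:approx} we may
replace $F$ by $S$. Now apply Lemma \ref{lem:meanvalue} to
$c_n(x)=e^{i\varphi}b_n(w_n(x)-\mathbf 1_{n\leq R})$. We have $|c_n|\leq b_n$ for $n>R$,
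while for $n\leq R$ the function $c_n$ tends to zero uniformly, by \eqref{eq:weights}.
\end{proof}

Every $n\geq1$ is uniquely of the form $qr^4$ with $q$ free of fourth powers, and then
$\lambda_n=r\lambda_q$. For such $q$ let $\Theta_q$ be independent random variables, uniform
on $[0,2\pi]$, and define
\begin{equation}\label{eq:model}
Z=\sum_qZ_q,\qquad Z_q=\sum_{r\geq1}b_{qr^4}\cos(r\Theta_q+\varphi).
\end{equation}
The $Z_q$ are independent and have mean zero. Since $d_4(qr^4)\leq d_4(q)d_4(r^4)$, they
satisfy
\begin{equation}\label{eq:Zq}
|Z_q|\ll d_4(q)q^{-5/8},\qquad\EE Z_q^2\geq b_q^2/2.
\end{equation}
The series for $Z$ converges in $L^2$. We let $\mu$ be the law of $Z$.

\begin{proof}[Proof of Theorem \ref{thm:distribution} and of the second part of Theorem \ref{thm:fields}]
By Besicovitch's theorem \cite{besicovitch}, the numbers $\lambda_q$ are linearly independent
over $\QQ$. Moreover $X^{-1}\int_1^Xe^{i\lambda x^{1/4}}dx\to0$ for $\lambda\neq0$. By Weyl's
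criterion, the vector $(\lambda_qx^{1/4})_{q\leq R}$ is equidistributed modulo $2\pi$.
Hence $F_R$ has a limiting distribution, namely the law of the part $Z^{(R)}$ of
\eqref{eq:model} with $qr^4\leq R$.

Now let $R\to\infty$. We have $Z^{(R)}\to Z$ in $L^2$, so Lemma \ref{lem:B2} shows that
\[
\lim_{X\to\infty}\frac1X\int_1^Xg(F(x))\,dx=\EE\,g(Z)
\]
for every bounded Lipschitz function $g$, and also for $g(u)=u^2$. Convergence in law
together with convergence of the second moments gives uniform integrability of $F^2$.
The limit formula therefore extends to all continuous $g$ with $g(u)\ll1+u^2$.

Next we bound the characteristic function of $Z$. If $Y$ has mean zero and $|Y|\leq1$, then
Taylor's formula gives $|\EE e^{iY}|\leq1-\frac13\EE Y^2$. Let $\xi$ be real with $|\xi|$
large, and put $P=C_0|\xi|^{8/5}$ with $C_0$ a large constant. For a prime $p\in(P,2P]$ with
$p\equiv1\pmod D$ we have $a(p)=4$, and \eqref{eq:Zq} gives $|\xi Z_p|\leq1$ and
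$\EE(\xi Z_p)^2\gg1$. There are $\gg P/\log P$ such primes. By independence, for some $c_0>0$,
\[
|\EE e^{i\xi Z}|\leq\exp\big(-c_0|\xi|^{8/5}/\log|\xi|\big).
\]
This decay is faster than exponential, so Fourier inversion shows that $\mu$ has a density
which extends to an entire function.

Finally, let $V$ be large and put $P=V^{8/3-\eps}$. By \eqref{eq:Zq},
\[
\sum_{q\leq P}\|Z_q\|_\infty\ll P^{3/8}(\log P)^3=o(V),\qquad
\sum_{q>P}\|Z_q\|_\infty^2\ll P^{-1/4}(\log P)^{15}.
\]
Hoeffding's inequality, applied to $\sum_{q>P}Z_q$, gives for some $c_1>0$
\[
\mu(\{u:|u|\geq V\})\leq2\exp\big(-c_1V^2P^{1/4}(\log P)^{-15}\big)\ll\exp(-V^{8/3-\eps}).\qedhere
\]
\end{proof}

\section{Short intervals}\label{sec:short}

In this section we prove Theorem \ref{thm:short}. Here $K=\QQ^4$, so that $\eta=1/7004$,
$b_n=d_4(n)/(2\pi n^{5/8})$, and $\lambda_n=8\pi n^{1/4}$. For $X\leq x\leq2X$ write
\[
x^*=x+\frac{x^{3/4}}L,\qquad h(x)=(x^*)^{1/4}-x^{1/4}.
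\]
Then $x^*\leq3X$ and $dx^*/dx\asymp1$, and Taylor expansion gives
\begin{equation}\label{eq:h}
\frac{x^*}x=1+O(X^{-1/4}),\qquad h(x)=\frac1{4L}+O(X^{-1/4}),\qquad Xh'(x)\ll X^{-1/4}.
\end{equation}
Consider the function
\[
W(x)=X^{-3/8}\big((x^*)^{3/8}S(x^*)-x^{3/8}S(x)\big)=\Re\sum_{n\geq1}c_n(x)e^{i\lambda_nx^{1/4}},
\]
where
\[
c_n(x)=e^{i\varphi}b_nX^{-3/8}\big((x^*)^{3/8}w_n(x^*)e^{i\lambda_nh(x)}-x^{3/8}w_n(x)\big).
\]
By \eqref{eq:h} we have $X\lambda_nh'(x)\ll(n/X)^{1/4}\ll1+n/N$. In view of
\eqref{eq:weights}, the $c_n$ satisfy the hypothesis of Lemma \ref{lem:meanvalue}, and
\[
|c_n(x)|=b_n\Big(\frac xX\Big)^{3/8}\bigg(2w_n(x)\Big|\sin\frac{\pi n^{1/4}}L\Big|
+O\Big(\frac{(n/X)^{1/4}}{(1+n/N)^2}\Big)\bigg).
\]
The error term contributes $O(X^{-1/4+\eps})$ to $\sum|c_n|^2$, and the weights $w_n$ are
removed by \eqref{eq:removew}. Thus Lemma \ref{lem:meanvalue} gives
\[
\frac1X\int_X^{2X}W(x)^2dx=\frac{4(2^{7/4}-1)}7\cdot\frac1{2\pi^2}
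\sum_{n\geq1}\frac{d_4(n)^2}{n^{5/4}}\sin^2\frac{\pi n^{1/4}}L+O(X^{-\eta+\eps}).
\]
The series is evaluated unconditionally in \cite[Lemma~3.3]{lester}, by partial summation:
for $L\geq2$,
\[
\sum_{n\geq1}\frac{d_4(n)^2}{n^{5/4}}\sin^2\frac{\pi n^{1/4}}L
=\frac{4^{16}\pi^2\mathfrak a}{2\cdot15!}\,\frac{(\log L)^{15}}L+O\Big(\frac{(\log L)^{14}}L\Big).
\]
For $L\leq X^{1/7005}$ the quantity $LX^{-\eta+\eps}$ is bounded by a fixed negative power
of $X$. Therefore
\[
\frac1X\int_X^{2X}W(x)^2dx=C\,\frac{(\log L)^{15}}L\Big(1+O\Big(\frac1{\log L}\Big)\Big).
\]
On the other hand, \eqref{eq:approx}, used at $x$ and at $x^*$, shows that
\[
\frac1X\int_X^{2X}\Big(\frac{\Delta_4(x^*)-\Delta_4(x)}{X^{3/8}}-W(x)\Big)^2dx\ll X^{-\eta+\eps}.
\]
This is smaller than the mean square of $W$ by a fixed power of $X$, and the triangle
inequality in $L^2$ completes the proof of Theorem \ref{thm:short}.\qed

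\end{document}
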